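\documentclass[11pt,a4paper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Lag}{\mathscr{L}}
\newcommand{\lda}{\lambda}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}

\begin{document}

\begin{center}
{\LARGE\bf Higher Hamiltonians and Baxter operators for Kac--Moody Gaudin models from infinitesimal coadjoint orbits}
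\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1cm}

\begin{abstract}
The Gaudin model of a symmetrisable Kac--Moody algebra has commuting quadratic Hamiltonians, but the usual source of higher ones, the centre at the critical level, is available only in finite type. We construct higher quantum Hamiltonians to all orders for every symmetrisable Kac--Moody algebra. The method has an analogue for the Lagrangian multiform of the classical model: we attach an additional coadjoint orbit of infinitesimal size and eliminate it. The closure relation for two such orbits, which involves only quadratic Hamiltonians, gives the commutativity of the whole family. For a generic twist we obtain a closed formula, free of divergences, and identify its classical limit with the diagonal form of the Lax matrix. In affine type this quantises the expansion of the monodromy matrix. On tensor products of highest weight modules, the Hamiltonians are generated by polynomial Baxter operators, one for each simple root. These satisfy the Bethe equations in operator form, so that every joint eigenvalue is a Miura oper. The results on commutativity and on the spectrum include the model without twist.
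\end{abstract}

\tableofcontents

\section{Introduction}

The quantum Gaudin model \cite{Ga} is defined by commuting quadratic Hamiltonians acting on a tensor product of modules over a Lie algebra $\g$. For $\g$ simple and finite-dimensional, Feigin, Frenkel and Reshetikhin \cite{FFR} completed them to a large commutative algebra, using the centre of the affinisation of $\g$ at the critical level. A constant term in the Lax matrix, which we call a twist, was added in \cite{Ry,FFTL}. The spectrum of this algebra is described by opers, and in type $A$ by polynomial solutions of a differential equation \cite{MTV}.

The quadratic Hamiltonians and their Bethe vectors make sense for every symmetrisable Kac--Moody algebra \cite{SV,RV,FMTV}. The affine case is of particular interest, since its classical limit contains many integrable field theories \cite{FF,Vi}. Feigin and Frenkel \cite{FF} conjectured that affine Gaudin models have higher quantum Hamiltonians, both local and non-local, with a spectrum described by affine opers. The construction of \cite{FFR} does not carry over, because the critical level is given by a sum over all roots, which diverges. Regularised versions of the free field realisation behind it are studied in \cite{Yo,Fr}. Eigenvalues of the local Hamiltonians were predicted in \cite{LVY1}, and cubic and quartic ones were constructed in \cite{LVY2,FY}. Non-local Hamiltonians were computed to low orders through Kondo line defects in \cite{GLVW}. For the related difference models there are commuting families coming from quantum toroidal algebras \cite{FJMM} and from quiver varieties \cite{MO}. For fixed weights, Varchenko \cite{Va2} attached a commutative algebra of operators to the critical set of the master function. To our knowledge, no construction has produced the non-local Gaudin Hamiltonians to all orders for a general Kac--Moody algebra.

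We give such a construction, which has a classical analogue in the setting of Caudrelier, Dell'Atti and Singh \cite{CDS}. They describe the classical Gaudin hierarchy by a Lagrangian multiform, in the sense of \cite{LN}, with one group-valued field for each coadjoint orbit, and show that its closure relation is equivalent to the involutivity of the Hamiltonians. They also obtain new multiforms from old ones by eliminating degrees of freedom. We introduce an additional orbit of infinitesimal size. Its elimination turns one quadratic Hamiltonian into a generating function for the higher ones, and the closure relation is inherited. The advantage is that this argument can be carried out with operators, and then involves only finite sums. Technically, the elimination is Bloch's degenerate perturbation theory \cite{Bl}. An auxiliary site was used for a related purpose in type $A$ in \cite{CT}.

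The main results, valid for every symmetrisable Kac--Moody algebra, are as follows.
\begin{enumerate}
\item The definition \eqref{defS} of an $\h$-valued series of operators $S(\lda)$, where $\h$ is the Cartan subalgebra, and the proof that all its coefficients commute, Theorem \ref{thm:comm}. The twist may be generic, zero, or on any wall of the dominant chamber.
\item For a generic twist, a closed formula for $S(\lda)$ and the identification of its classical limit, Theorem \ref{thm:formula}.
\item The existence of polynomial Baxter operators satisfying the Bethe equations, Theorem \ref{thm:baxter}. Hence every joint eigenvalue is a Miura oper, Corollary \ref{cor:spec}.
\item In affine type, commuting quantum versions of the traces of the monodromy matrix, to all orders at infinity.
\end{enumerate}
These results concern the non-local Hamiltonians. We prove nothing about locality, and Section \ref{sec:ccl} lists the cases that remain.

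Section \ref{sec:back} fixes the notation and explains the classical mechanism. Section \ref{sec:main} contains the construction and the first two results. In Section \ref{sec:bethe} we obtain Bethe vectors from a factorisation problem and compute the eigenvalues of $S(\lda)$ on them. Section \ref{sec:baxter} deals with Baxter operators, and Section \ref{sec:affine} illustrates the results for affine algebras. Section \ref{sec:ccl} contains concluding remarks.

\section{Background material}\label{sec:back}

\subsection{Kac--Moody algebras and Gaudin Hamiltonians}

Let $\h$ be a finite-dimensional complex vector space with a nondegenerate symmetric form $(\,,)$, and let $\alpha_i\in\h$, $i\in I$, be linearly independent. Put $b_{ij}=(\alpha_i,\alpha_j)$. Let $\g=\n_-\oplus\h\oplus\n_+$ be the Lie algebra generated by the abelian algebra $\h$ and elements $e_i,f_i$ with
\[
[h,e_i]=(\alpha_i,h)e_i\,,\qquad [h,f_i]=-(\alpha_i,h)f_i\,,\qquad [e_i,f_j]=\delta_{ij}\alpha_i\,,
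\]
modulo the largest ideal meeting $\h$ trivially. Every symmetrisable Kac--Moody algebra is of this form. It will be useful to allow arbitrary complex $b_{ij}$. We write $\Gamma=\sum_i\mathbb{Z}_{\ge0}\alpha_i$ and fix $\rho\in\h$ with $(\rho,\alpha_i)=b_{ii}/2$.

The form extends to a nondegenerate invariant form on $\g$ with $(e_i,f_j)=\delta_{ij}$ \cite[Theorem 2.2]{Kac}. Choose dual bases $E_a$ of $\n_+$ and $F_a$ of $\n_-$, of weights $\pm\xi_a$, and complete them by dual bases of $\h$ to dual bases $X_A$, $X^A$ of $\g$. Set
\[
\Omega=\sum_AX_A\otimes X^A=\Omega^0+\Omega^++\Omega^-\,,\qquad \Omega^+=\sum_aF_a\otimes E_a\,,\quad \Omega^-=\sum_aE_a\otimes F_a\,.
\]
The $\n_-\otimes\g$ component of the invariance of $\Omega$ under $f_i$ reads
\begin{equation}\label{inv}
\sum_aF_a\otimes[E_a,f_i]=\sum_a[f_i,F_a]\otimes E_a+f_i\otimes\alpha_i\,.
\end{equation}
By \cite[Proposition 9.11]{Kac}, the relations among the $f_i$ are generated in degrees $\eta\in\Gamma$ of height at least $2$ with $(\eta,\eta)=2(\rho,\eta)$. In particular,
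\begin{equation}\label{free}
\n_-\text{ is the free Lie algebra on the }f_i\text{ if all }b_{ij}>0\,.
\end{equation}

We call a module $V$ over $\g$, or over $\g[u]$, \emph{bounded} if it is a direct sum of weight spaces for $\h$ and, for each $\gamma$, only finitely many $\eta\in\Gamma$ have $V_{\gamma+\eta}\neq0$. The currents acting on a bounded $\g[u]$-module are
\[
X(\lda)=\sum_{n\ge0}\lda^{-n-1}\,Xu^n\,,\qquad X\in\g\,.
\]
Given a twist $\mu\in\h$, the quantum Lax matrix is
\begin{equation}
L(\lda)=1\otimes\mu+\sum_AX_A(\lda)\otimes X^A\,.
\end{equation}
It acts on $V\otimes M$ for any highest weight $\g$-module $M$. With two such modules $M_1,M_2$, the operators
\begin{equation}\label{H12}
H_1=L_1(\lda_1)+\frac{\Omega_{12}}{\lda_1-\lda_2}\,,\qquad H_2=L_2(\lda_2)+\frac{\Omega_{12}}{\lda_2-\lda_1}
\end{equation}
on $V\otimes M_1\otimes M_2$ commute. This is the classical Yang--Baxter equation for $\Omega/(\lda_1-\lda_2)$. It follows from the invariance of $\Omega$ and the relation $(\lda_2-\lda_1)[X(\lda_1),Y(\lda_2)]=[X,Y](\lda_1)-[X,Y](\lda_2)$.

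The main example is $V=V_1\otimes\dots\otimes V_N$, where $V_r$ is a highest weight module with highest weight $\Lambda_r$, and $u$ is evaluated at distinct points $z_r$. Then $X(\lda)=\sum_rX^{(r)}/(\lda-z_r)$, and the Gaudin Hamiltonians are
\begin{equation}
\mathsf{H}_r=\mu^{(r)}+\sum_{s\neq r}\frac{\Omega_{rs}}{z_r-z_s}\,.
\end{equation}

Let $I_0=\{i:(\mu,\alpha_i)=0\}$ and $\Gamma_0=\sum_{i\in I_0}\mathbb{Z}_{\ge0}\alpha_i$. Let $\mathfrak{l}=\n_-^0\oplus\h\oplus\n_+^0$ be the subalgebra generated by $\h$ and the $e_i,f_i$ with $i\in I_0$. The Gaudin Hamiltonians commute with $\mathfrak{l}$, so they act on
\begin{equation}
\cV=(V/\n_-^0V)_\gamma\,.
\end{equation}
This is the space on which we construct the higher Hamiltonians. We assume throughout that
\begin{align}
(\mu,\eta)&\neq0&&\text{for }\eta\in\Gamma\setminus\Gamma_0\,,\label{A1}\\
(\eta,2\gamma+2\rho+\eta)&\neq0&&\text{for }\eta\in\Gamma_0\setminus\{0\}\text{ with }V_{\gamma+\eta}\neq0\,.\label{A2}
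\end{align}
Condition \eqref{A1} holds whenever all $(\mu,\alpha_i)\ge0$, and in particular for $\mu=0$. We call $\mu$ \emph{generic} if it satisfies \eqref{A1} with $I_0=\emptyset$. Then $\cV=V_\gamma$ and \eqref{A2} is empty.

The Casimir operator $C$ of $\mathfrak{l}$ acts on $V_\gamma$ as $(\gamma,\gamma+2\rho)+2\sum_{\xi_a\in\Gamma_0}F_aE_a$ and commutes with $\mathfrak{l}$ \cite[Theorem 2.6]{Kac}. Thus $C-(\gamma',\gamma'+2\rho)$ maps $V_{\gamma'}$ into $\n^0_-V$. By downward induction on the weight, the product
\begin{equation}\label{cas}
\prod_{\eta}\big(C-(\gamma,\gamma+2\rho)-(\eta,2\gamma+2\rho+\eta)\big)\,,
\end{equation}
taken over the $\eta$ in \eqref{A2}, annihilates each of the spaces $V_{\gamma+\eta}$. It therefore annihilates $(\n_-^0V)_\gamma$ too. By \eqref{A2}, $C-(\gamma,\gamma+2\rho)$ is invertible on all these spaces.

\subsection{The Gaudin multiform and an additional orbit}\label{sec:class}

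This subsection is motivation, and no proof depends on it. The classical Lax matrix is $L(\lda)=\mu+\sum_r\phi_r\Lambda_r\phi_r^{-1}/(\lda-z_r)$, with group-valued fields $\phi_r$. The multiform of \cite{CDS} for the quadratic flows is
\[
\Lag=\sum_r(\Lambda_r,\phi_r^{-1}d\phi_r)-\sum_r\mathsf{H}_r\,dt_r\,.
\]
It is shown there that, for multiforms of this type, the coefficient of $dt_r\wedge dt_s$ in $d\Lag$ is a Poisson bracket of Hamiltonians up to a term quadratic in the Euler--Lagrange equations. So closure on shell is the same as involutivity.

Now add a site at the point $\lda$, carrying the orbit of $\eps\nu$ with $\nu\in\h$. We call it a \emph{probe}. It contributes
\[
\eps\,(\nu,\phi^{-1}d\phi)-\eps\,\big(\nu,\phi^{-1}L(\lda)\phi\big)\,dt\,.
\]
To first order in $\eps$, the probe sees a frozen $L(\lda)$. It is stationary when $\phi^{-1}L(\lda)\phi=\sigma(\lda)$ lies in $\h$, and eliminating $\phi$ leaves the potential $\eps(\nu,\sigma(\lda))$. The components of $\sigma$ are invariant functions of the Lax matrix, so they generate the higher Hamiltonians. With two probes, the term of order $\eps_1\eps_2$ in the closure relation states that $\sigma(\lda_1)$ and $\sigma(\lda_2)$ are in involution.

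In the quantum model, the orbits become Verma modules and the closure relation becomes $[H_1,H_2]=0$ for the operators \eqref{H12}.

\section{Higher Hamiltonians from an infinitesimal orbit}\label{sec:main}

\subsection{The Hamiltonians and their commutativity}

We treat $p=1$ and $p=2$ probes together, omitting all terms with index $2$ when $p=1$. Let $R=\CC[\eps_1,\eps_2]/(\eps_1^2,\eps_2^2)$, and let $M_k$ be the Verma module over $R$ with highest weight $\eps_k\nu_k$, where $\nu_k\in\h$. As an $\n_-$-module, $M_k=U(\n_-)\otimes R$. We say that $U(\n_-)_{-\eta}$ has \emph{depth} $\eta$. Put $\lda_1=\lda$ and $\lda_2=c\lda$. Here $c\neq0,1$ is such that $(\mu,\eta)+c(\mu,\eta')\neq0$ whenever $\eta,\eta'\in\Gamma$ are not both in $\Gamma_0$. By \eqref{A1}, this excludes countably many values.

Let $\cH$ be the component of weight $\gamma$ in the coinvariants of $V\otimes U(\n_-)^{\otimes p}$ for the diagonal action of $\n^0_-$. The augmentation of $U(\n_-)$ induces a surjection $\pi:\cH\to\cV$. The operators \eqref{H12} act on $\cH((\lda^{-1}))\otimes R$. Define
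\[
K=\lda_1H_1+\lda_2H_2\,,\qquad K_0=K|_{\eps_1=\eps_2=0}\,,\qquad\cN=\ker K^3\,.
\]
The following lemma eliminates the probes.

\begin{lemma}\label{lem:elim}
We have $\pi K_0=0$. On $\ker\pi$ the operator $K_0$ is invertible, and its inverse contains no positive power of $\lda$. The map $\pi:\cN\to\cV((\lda^{-1}))\otimes R$ is an isomorphism.
\end{lemma}

\begin{proof}
At $\eps_k=0$, the augmentation is a morphism from $M_k$ to the trivial $\g$-module. Each term of $H_k$ contains an element of $\g$ acting on $M_k$. Hence $\pi K_0=0$. Next,
\[
K_0=\lda D+\Omega_{V1}+\Omega_{V2}+\Omega_{12}+O(\lda^{-1})\,,\qquad D=\mu^{(1)}+c\mu^{(2)}\,.
\]
Write $\cH=\cH'\oplus\cH''$, where $\cH'$ is the part in which the depths of both probes lie in $\Gamma_0$. Then $D$ vanishes on $\cH'$ and is invertible on $\cH''$, and $\cH''\subset\ker\pi$. Restrict $K_0$ to $\ker\pi=(\cH'\cap\ker\pi)\oplus\cH''$ and divide its $\cH''$ component by $\lda$. The result is
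\[
\begin{pmatrix}P&*\\0&D\end{pmatrix}+O(\lda^{-1})\,,
\]
where $P$ is the block of $\Omega_{V1}+\Omega_{V2}+\Omega_{12}$ from $\cH'$ to itself.

Only $\h$ and the roots of $\mathfrak{l}$ contribute to $P$. So $2P$ is the Casimir operator of the diagonal action of $\mathfrak{l}$ minus those of the three factors. The first acts on coinvariants as $(\gamma,\gamma+2\rho)$. Those of the probes vanish on $U(\n^0_-)$, as the highest weight is $0$. Thus $2P=(\gamma,\gamma+2\rho)-C$, with $C$ acting on $V$. The space $\cH'\cap\ker\pi$ is spanned by tensors whose first factor lies in some $V_{\gamma+\eta}$ with $\eta\in\Gamma_0\setminus\{0\}$. By \eqref{cas}, $P$ is invertible there. This proves the second claim.

It follows that $\cH((\lda^{-1}))=\ker K_0\oplus\ker\pi$, with $K_0$ zero on one summand and invertible on the other. Filter $\cH((\lda^{-1}))\otimes R$ by powers of the maximal ideal of $R$. There are at most three graded pieces, and $K$ acts on each as $K_0$. A decomposition into a nilpotent part and an invertible part passes to extensions. So the whole space is $\ker K^3\oplus\operatorname{im}K^3$, and the associated graded space of $\cN$ is $\ker K_0\otimes R$. The map $\pi$ is bijective on it, hence on $\cN$.
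\end{proof}

Take $p=1$, and write the probe Hamiltonian as $H=L(\lda)=H_0+\eps\dot H$, where the highest weight is $\eps\nu$. By the lemma, there is a unique map $\Psi:\cV\to\cH((\lda^{-1}))$ with
\begin{equation}\label{Psi}
H_0\Psi=0\,,\qquad\pi\Psi=\mathrm{id}\,.
\end{equation}
It equals $\iota-K_0^{-1}K_0\iota$ for any section $\iota:\cV\to\cH'$ of $\pi$, so it has no positive power of $\lda$. We define
\begin{equation}\label{defS}
S_\nu(\lda)=\pi\dot H\,\Psi\ \in\End(\cV)[[\lda^{-1}]]\,.
\end{equation}
This is linear in $\nu$, and we write $S_\nu=(\nu,S)$. If $\psi\in\cN$, then $\psi\equiv\Psi\pi\psi$ modulo $\eps$. Since $\pi H_0=0$, we get
\begin{equation}\label{eff}
\pi H\psi=\eps\,S_\nu(\lda)\,\pi\psi\qquad\text{for }\psi\in\cN\,.
\end{equation}
In other words, $\eps S_\nu$ is the Hamiltonian which remains when the probe is eliminated. By uniqueness in \eqref{Psi}, it commutes with morphisms of $\g[u]$-modules. Here is the first main result.

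\begin{theorem}\label{thm:comm}
Let $V$ be a bounded $\g[u]$-module and assume \eqref{A1}--\eqref{A2}. Then the coefficients of the series $S_\nu(\lda)$, $\nu\in\h$, commute with each other.
\end{theorem}

\begin{proof}
Take $p=2$. The operators $H_1,H_2$ commute with each other, hence with $K$, so they preserve $\cN$. Transporting them by $\pi$ gives commuting operators $\widehat H_1,\widehat H_2$ on $\cV((\lda^{-1}))\otimes R$.

Set $\eps_2=0$ and apply the augmentation to the second probe only. This map intertwines $H_2$ with $0$, and $H_1$ with the Hamiltonian of a single probe. It therefore sends $\cN$ into the corresponding space for one probe. By \eqref{eff}, modulo $\eps_2$ we have $\widehat H_2\equiv0$ and $\widehat H_1\equiv\eps_1S_{\nu_1}(\lda)$. Exchanging the probes gives the analogous statement modulo $\eps_1$. Hence
\[
\widehat H_1=\eps_1S_{\nu_1}(\lda)+O(\eps_1\eps_2)\,,\qquad\widehat H_2=\eps_2S_{\nu_2}(c\lda)+O(\eps_1\eps_2)\,,
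\]
and
\[
0=[\widehat H_1,\widehat H_2]=\eps_1\eps_2\,[S_{\nu_1}(\lda),S_{\nu_2}(c\lda)]\,.
\]
Write $S_\nu=\sum_nS_{\nu,n}\lda^{-n}$. For each $n$, we have $\sum_{k+l=n}c^{-l}[S_{\nu_1,k},S_{\nu_2,l}]=0$ for infinitely many $c$. So every term vanishes.
\end{proof}

\subsection{Closed formula and classical limit}

In this subsection $\mu$ is generic. Let $v_0$ be the highest weight vector of the Verma module $M(0)$ of weight $0$. Define a linear map $J_\nu$ from the part of $M(0)$ of non-zero depth to $\n_-$ by taking the component along $v_0$ of $\sum_aF_a\otimes E_am$ in the Verma module of weight $\nu$. Repeated use of \eqref{inv} gives
\[
J_\nu(f_{i_1}\cdots f_{i_k}v_0)=(\nu,\alpha_{i_k})\,[f_{i_1},[\dots,[f_{i_{k-1}},f_{i_k}]\dots]]\,.
\]

\begin{theorem}\label{thm:formula}
Let $\mu$ be generic. On every bounded $\g[u]$-module,
\begin{equation}\label{formula}
S_\nu(\lda)=(\nu,\mu)+\nu(\lda)+\sum_{k\ge1}\ \sum_{A_1,\dots,A_k}\frac{J_\nu(X^{A_k}\cdots X^{A_1}v_0)(\lda)\ X_{A_k}(\lda)\cdots X_{A_1}(\lda)}{(\mu,\eta_k)\cdots(\mu,\eta_1)}\,.
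\end{equation}
Here $\eta_j$ is the weight of $X_{A_j}\cdots X_{A_1}$, and the sum is restricted to sequences with all $\eta_j\in\Gamma\setminus\{0\}$. Moreover:
\begin{enumerate}
\item Each coefficient of \eqref{formula} is a finite sum on each weight space.
\item The $S_{\nu,n}$, for $n\ge1$ and $\nu$ in a basis of $\h$, satisfy no polynomial relation valid on all bounded modules.
\item Replace the currents $X(\lda)$ by the commuting quantities $(X,\ell(\lda))$, where $\ell\in\lda^{-1}\g[[\lda^{-1}]]$. Then \eqref{formula} becomes $(\nu,\sigma(\lda))$, where $\sigma\in\h[[\lda^{-1}]]$ is conjugate to $\mu+\ell$ under $\exp(\lda^{-1}\g[[\lda^{-1}]])$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $H_0=D+W$, where $D$ acts by $-(\mu,\eta)$ in depth $\eta$ and $W=\sum_AX_A(\lda)\otimes X^A$. The image of $W$ lies in $\ker\pi$. So the solution of \eqref{Psi} is
\[
\Psi x=\sum_{k\ge0}(-D^{-1}W)^k(x\otimes v_0)\,.
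\]
The map $\pi\dot H$ sends $x\otimes v_0$ to $((\nu,\mu)+\nu(\lda))x$. For $m$ of non-zero depth, it sends $x\otimes m$ to $J_\nu(m)(\lda)x$. This gives \eqref{formula}.

The $k$-th term is $O(\lda^{-k-1})$. It acts on $V_\gamma$ through the spaces $V_{\gamma+\eta_j}$, of which finitely many are non-zero, and root spaces are finite-dimensional. This proves the first statement. On the highest weight vector of a Verma module over $\g[u]$, the operator $S_{\nu,n}$ acts as $\nu u^{n-1}$. These eigenvalues are arbitrary, which proves the second.

For the third, $\ad\mu$ is invertible on $\n_\pm$, so one finds order by order $g$ and $\sigma$ with $\mu+\ell=\Ad_g\sigma$. After the substitution, $H$ becomes the action of $\mu+\ell$ on the Verma module of weight $\eps\nu$, and \eqref{formula} is still $\pi\dot H\Psi$ with $\Psi$ as in \eqref{Psi}. The vector $\psi=gv_0/\pi(gv_0)$ satisfies $H\psi=\eps(\nu,\sigma)\psi$ and $\pi\psi=1$. So $\psi\equiv\Psi$ modulo $\eps$, and applying $\pi$ gives $\pi\dot H\Psi=(\nu,\sigma)$.
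\end{proof}

\begin{remark}
The third statement is the classical limit in the usual sense. The rescaled generators $\hbar^{n+1}Xu^n$ satisfy the relations of $\g[u]$ with the bracket multiplied by $\hbar$. Inserting them in \eqref{formula} multiplies $S_{\nu,n}$ by $\hbar^n$. So the same formula gives commuting operators for every $\hbar\neq0$, and it gives $(\nu,\sigma)$ at $\hbar=0$.
\end{remark}

\begin{remark}
The sums which define the critical level never appear. The reason is that every partial product in \eqref{formula} raises the weight of the vector on which it acts. With all generators evaluated at $\lda$, the first terms are
\begin{align}
S_\nu={}&(\nu,\mu)+\nu+\sum_a\frac{(\nu,\xi_a)}{(\mu,\xi_a)}F_aE_a-\sum_a\frac{(\nu,\xi_a)}{(\mu,\xi_a)^2}F_a\,\xi_a\,E_a+\sum_{a,b}\frac{(\nu,\xi_b)\,[F_a,F_b]\,E_aE_b}{(\mu,\xi_a+\xi_b)(\mu,\xi_b)}\nonumber\\
&+\sum_{\xi_b-\xi_a\in\Gamma\setminus\{0\}}\frac{(\nu,\xi_b-\xi_a)\,[E_a,F_b]\,F_aE_b}{(\mu,\xi_b-\xi_a)(\mu,\xi_b)}+O(\lda^{-4})\,.\label{low}
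\end{align}
The coefficients of $\lda^{-2}$ are the dynamical Hamiltonians of \cite{FMTV}.
\end{remark}

\section{Bethe vectors from factorisation}\label{sec:bethe}

From now on $V=V_1\otimes\dots\otimes V_N$ with $N\ge1$, and $v_r$ is the highest weight vector of $V_r$. Let $\beta_1,\dots,\beta_m$ be simple roots, with repetitions allowed, and let $y_j$ be the generator $f_i$ of weight $-\beta_j$. Put $\beta=\sum_j\beta_j=\sum_im_i\alpha_i$ and $\gamma=\sum_r\Lambda_r-\beta$. Take points $w_1,\dots,w_m$, distinct from each other and from the $z_r$. For $J\subset\{1,\dots,m\}$, set
\[
\omega_J(z)=\sum_{(j_1,\dots,j_k)}\frac{y_{j_1}\cdots y_{j_k}}{(w_{j_1}-w_{j_2})\cdots(w_{j_{k-1}}-w_{j_k})(w_{j_k}-z)}\,,
\]
the sum being over all orderings of $J$, with $\omega_\emptyset=1$. The Bethe vector is
\[
\omega(w)=\sum_{\mathbf J}\omega_{\mathbf J}\,,\qquad\omega_{\mathbf J}=\omega_{J_1}(z_1)v_1\otimes\dots\otimes\omega_{J_N}(z_N)v_N\,,
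\]
where $\mathbf J$ runs over the decompositions $\{1,\dots,m\}=J_1\sqcup\dots\sqcup J_N$. We also introduce
\begin{align*}
\cB_j&=\Big(\beta_j\,,\ \mu+\sum_r\frac{\Lambda_r}{w_j-z_r}-\sum_{l\neq j}\frac{\beta_l}{w_j-w_l}\Big)\,,\\
\mathcal{E}_r&=\Big(\Lambda_r\,,\ \mu+\sum_{s\neq r}\frac{\Lambda_s}{z_r-z_s}-\sum_j\frac{\beta_j}{z_r-w_j}\Big)\,.
\end{align*}
The Bethe equations are $\cB_j=0$. A solution is \emph{nondegenerate} if the matrix $\partial\cB_j/\partial w_l$ is invertible. The next proposition is due in substance to \cite{SV,RV,FMTV}. We include a proof for arbitrary $b_{ij}$ and $\mu$. It uses a factorisation in the loop group of $\n_-$, of the kind which underlies the Gaudin orbits in \cite{CDS}.

\begin{proposition}\label{prop:bethe}
We have the identities
\[
\mathsf{H}_r\,\omega(w)=\sum_{\mathbf J}\Big(\mathcal{E}_r-\sum_{j\in J_r}\cB_j\Big)\omega_{\mathbf J}\,,\qquad e_i\,\omega(w)=\sum_{j:\,\beta_j=\alpha_i}\big(\cB_j-(\mu,\alpha_i)\big)\,\omega(w\setminus w_j)\,.
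\]
\end{proposition}

\begin{proof}
Let $\theta_1,\dots,\theta_m$ be commuting variables with $\theta_j^2=0$, and put $G(z)=\sum_J\theta_J\,\omega_J(z)$, where $\theta_J=\prod_{j\in J}\theta_j$. Write $G_q=G|_{\theta_q=0}$ and $\mathsf{n}_q=\theta_q\partial/\partial\theta_q$. By definition,
\[
G(z)=1+\sum_q\frac{\theta_qG_q(w_q)\,y_q}{w_q-z}\,.
\]
So $G(\infty)=1$, and near $w_q$ we have the factorisation
\begin{equation}\label{fact}
G(z)=\widetilde G(z)\,\exp\Big(\frac{\theta_qy_q}{w_q-z}\Big)\,,
\end{equation}
with $\widetilde G$ regular and invertible at $w_q$, and $\theta_q\widetilde G=\theta_qG_q$. It follows that $(\mathsf{n}_qG)G^{-1}$ has a single pole and vanishes at infinity:
\begin{equation}\label{nG}
\mathsf{n}_qG(z)=\frac{\ell_q}{w_q-z}\,G(z)\,,\qquad\ell_q=\theta_q\Ad_{G_q(w_q)}y_q\,.
\end{equation}
Thus $G=(1+\ell_q/(w_q-z))G_q$. By induction on $m$, $G$ is a product of exponentials of elements of $\n_-$ with nilpotent coefficients.

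For such a product $g$, put $\Pi(g)=\Omega^+-(\Ad_g\otimes\Ad_g)\Omega^+$. Then $\Pi(gg')=\Pi(g)+(\Ad_g\otimes\Ad_g)\Pi(g')$, and \eqref{inv} gives $\Pi(e^{\theta y_q})=\theta\,y_q\otimes\beta_q$ when $\theta^2=0$. Reading off the poles from \eqref{fact}, we find
\[
\Pi(G(z))=\sum_q\frac{\ell_q\otimes\Ad_{G_q(w_q)}\beta_q}{w_q-z}=\sum_q\frac{\ell_q}{w_q-z}\otimes\Big(\beta_q+\sum_{l\neq q}\frac{(\beta_q,\beta_l)\,\ell_l}{w_l-w_q}\Big)\,.
\]
The second equality uses \eqref{nG} and $[h,G]=-\sum_l(\beta_l,h)\,\mathsf{n}_lG$ for $h\in\h$. Let $v$ be a highest weight vector of weight $\Lambda$. The second factor of $(\Ad_G\otimes\Ad_G)\Omega^+$ kills $G(z)v$. Applying the last formula to $G(z)v$, and using the same two relations again, we obtain
\begin{equation}\label{coact}
\sum_aF_a\otimes E_aG(z)v=\sum_q\ell_q\otimes\Big(\frac{(\beta_q,\Lambda)}{w_q-z}-\sum_{l\neq q}\frac{(\beta_q,\beta_l)\,\mathsf{n}_l}{w_q-w_l}\Big)G(z)v\,.
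\end{equation}
The vector $\omega(w)$ is the coefficient of $\theta_1\cdots\theta_m$ in $G(z_1)v_1\otimes\dots\otimes G(z_N)v_N$. Taking the component of \eqref{coact} along $f_i$ and summing over the sites gives the formula for $e_i\omega$.

For given $\mathbf J$, let the $r$-th \emph{cluster} consist of the point $z_r$ with charge $\Lambda_r$ and the points $w_j$, $j\in J_r$, with charges $-\beta_j$. Denote the positions and charges in the $r$-th cluster by $x,\kappa$, and those in the $s$-th by $x',\kappa'$. By \eqref{coact} at the site $s$ and \eqref{nG} at the site $r$, the vector $\Omega^+_{rs}\omega$ is obtained by multiplying each $\omega_{\mathbf J}$ by
\[
-\sum(\kappa,\kappa')\,\frac{x-z_r}{x-x'}\,.
\]
For $\Omega^-_{rs}$ we exchange $r$ and $s$, and for $\Omega^0_{rs}$ the multiplier is $\sum(\kappa,\kappa')$. The three add up to $(z_r-z_s)\sum(\kappa,\kappa')/(x-x')$. So the multiplier for $\mathsf{H}_r$ is
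\[
\sum_{x}\Big(\kappa\,,\ \mu+\sum_{x'}\frac{\kappa'}{x-x'}\Big)\,,
\]
where $x'$ runs over all the other clusters. We may let $x'$ run over all points other than $x$, as the added terms cancel in pairs. The result is $\mathcal{E}_r-\sum_{j\in J_r}\cB_j$.
\end{proof}

\begin{corollary}\label{cor:eig}
If $w$ is a nondegenerate solution of the Bethe equations, then the image $\bar\omega$ of $\omega(w)$ in $\cV$ satisfies
\begin{equation}\label{eig}
S(\lda)\,\bar\omega=\Big(\mu+\sum_r\frac{\Lambda_r}{\lda-z_r}-\sum_j\frac{\beta_j}{\lda-w_j}\Big)\bar\omega\,.
\end{equation}
If $\omega(w)\neq0$, then $\bar\omega\neq0$.
\end{corollary}

\begin{proof}
The operator $H$ is the Gaudin Hamiltonian of an additional site at $\lda$ with highest weight $\eps\nu$. The Bethe equations of the enlarged model are $\cB_j+\eps(\beta_j,\nu)/(w_j-\lda)=0$. By nondegeneracy, they have a solution over $\CC((\lda^{-1}))[\eps]/(\eps^2)$ which reduces to $w$. Proposition \ref{prop:bethe} is polynomial in the weights and rational in the points, so it holds over this ring. It gives an eigenvector $\psi$ of $H$ whose eigenvalue is $\eps$ times the pairing of $\nu$ with the bracket in \eqref{eig}. Hence $\psi\in\cN$. Since $\pi\psi\equiv\bar\omega$ modulo $\eps$, equation \eqref{eff} gives \eqref{eig}.

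By Proposition \ref{prop:bethe}, $e_i\omega=0$ for $i\in I_0$. So $C-(\gamma,\gamma+2\rho)$ kills $\omega$. This operator is invertible on $(\n_-^0V)_\gamma$, which proves the last statement.
\end{proof}

\section{Baxter operators and the spectrum}\label{sec:baxter}

Bethe vectors need not span $\cV$. We now show that \eqref{eig} nevertheless holds as an identity of operators. This is the Gaudin analogue of the polynomiality of Baxter operators, proved for quantum affine algebras in \cite{FH}.

\begin{theorem}\label{thm:baxter}
Let $V_1,\dots,V_N$ be arbitrary highest weight modules. Assume \eqref{A1}, and that $(\eta,2\gamma+2\rho+\eta)\neq0$ for all $\eta\in\Gamma_0\setminus\{0\}$ with $\beta-\eta\in\Gamma$. Then there are unique monic polynomials $Q_i(\lda)\in\End(\cV)[\lda]$, of degrees $m_i$ and with commuting coefficients, such that
\begin{equation}\label{SQ}
S(\lda)=\mu+\sum_r\frac{\Lambda_r}{\lda-z_r}-\sum_{i\in I}\alpha_i\,Q_i'(\lda)Q_i(\lda)^{-1}\,.
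\end{equation}
Moreover,
\begin{equation}\label{miura}
\frac12\big(S(\lda),S(\lda)\big)-\big(\rho,S'(\lda)\big)=\frac12(\mu,\mu)+\sum_r\left(\frac{(\Lambda_r,\Lambda_r+2\rho)}{2(\lda-z_r)^2}+\frac{\mathsf{H}_r}{\lda-z_r}\right).
\end{equation}
\end{theorem}

\begin{proof}
We make the matrix $(b_{ij})$ a parameter, as in \cite{SV}, and check the statement in a region where Bethe vectors form a basis.

\emph{A model depending on parameters.} Let $\mathfrak{f}$ be the free Lie algebra on the $f_i$ and let $T=U(\mathfrak{f})$. Every highest weight module is a quotient of $T$. By \eqref{inv}, its map $\Delta(x)=\sum_aF_a\otimes E_ax$ is induced by the map $\Delta:T\to\mathfrak{f}\otimes T$ defined by
\[
\Delta(1)=0\,,\qquad\Delta(f_ix)=(1\otimes f_i+\ad f_i\otimes1)\Delta(x)+(\alpha_i,\Lambda-\eta)\,f_i\otimes x\,,
\]
where $\Lambda$ is the highest weight and $x$ has depth $\eta$. So the operators $\Omega_{rs}$, $\mathsf{H}_r$ and $H$ lift to tensor powers of $T$. Subtract from each its value on the product of the highest weight vectors. The lifts then depend only on the parameters
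\begin{equation}\label{par}
b_{ij}\,,\qquad(\Lambda_r,\alpha_i)\,,\qquad(\mu,\alpha_i)\ \ (i\notin I_0)\,,\qquad z_r\,,
\end{equation}
and on $\eps(\nu,\alpha_i)$, polynomially except for the denominators $z_r-z_s$. We keep $I_0$ and $\beta$ fixed. Let $\mathcal P$ be the Zariski open set on which the $z_r$ are distinct and the inequalities \eqref{A1}--\eqref{A2} hold for all $\eta$ with $\beta-\eta\in\Gamma$.

Let $\mathcal U\subset\mathcal P$ be the set of real points at which $(b_{ij})$ is invertible and
\[
b_{ij}>0\,,\qquad(\Lambda_r,\alpha_i)<0\,,\qquad(\mu,\alpha_i)>0\ \ (i\notin I_0)\,,\qquad z_1<\dots<z_N\,.
\]
It is Zariski dense. At a point of $\mathcal U$, take $\h=\bigoplus_i\CC\alpha_i$. By \eqref{free}, the copies of $T$ are then Verma modules.

The first two claims of Lemma \ref{lem:elim} came from polynomial identities. These are the commutation with the $f_i$ for $i\in I_0$, the relation $\pi K_0=0$, and the equation for $P$ given by \eqref{cas}. They hold on $\mathcal U$, hence on $\mathcal P$. So \eqref{Psi}--\eqref{defS} define series on the finite-dimensional space
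\[
\cV_T=\Big(T^{\otimes N}\Big/\sum_{i\in I_0}f_i\,T^{\otimes N}\Big)_{\text{depth }\beta}\,,
\]
of the form
\[
S_\nu=\Big(\nu\,,\ \mu+\sum_r\frac{\Lambda_r}{\lda-z_r}\Big)-\sum_i(\nu,\alpha_i)\,Y_i(\lda)\,.
\]
The coefficients of the $Y_i$ are regular functions on $\mathcal P$. At the parameters of the theorem, these series descend to $\cV$ and induce its $S_\nu$, by uniqueness in \eqref{Psi}.

\emph{A basis of Bethe vectors.} Fix a point of $\mathcal U$. We use the electrostatic argument of Stieltjes, as extended in \cite{Va1}. For real $w$ we have $\cB_j=-\partial\Phi/\partial w_j$, where
\[
\Phi=\sum_{j<l}(\beta_j,\beta_l)\log|w_j-w_l|-\sum_{j,r}(\Lambda_r,\beta_j)\log|w_j-z_r|-\sum_j(\mu,\beta_j)\,w_j\,.
\]
All the logarithms have positive coefficients. So $\Phi$ has negative definite Hessian on each chamber of its domain, and tends to $-\infty$ at the walls. Consider the chambers in which all $w_j>z_1$, and in which the largest of the $w_j$ either lies below $z_N$ or has $(\mu,\beta_j)>0$. On such a chamber $\Phi$ also tends to $-\infty$ at infinity. It therefore has a critical point there, which is a nondegenerate solution of the Bethe equations.

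Read the roots $\beta_j$ from right to left in each of the intervals $(z_1,z_2),\dots,(z_N,\infty)$. Up to permutations of variables with equal roots, these chambers correspond to $N$-tuples of words in the alphabet $I$, of total depth $\beta$, whose last word does not begin with a letter of $I_0$. The words which do not begin with such a letter form a basis of $T$ as a left module over the subalgebra generated by the $f_i$, $i\in I_0$. Hence the number of these $N$-tuples is $\dim\cV_T$.

In $\omega(w)$, the coefficients of the monomials which act on the first site only add up to $\prod_j(w_j-z_1)^{-1}$, by induction on $m$. So $\omega(w)\neq0$. By Corollary \ref{cor:eig}, its image in $\cV_T$ is non-zero and is an eigenvector of $Y_i$ with eigenvalue
\[
\sum_{j:\,\beta_j=\alpha_i}\frac1{\lda-w_j}\,.
\]
These eigenvalues determine the $N$-tuple of words. So the Bethe vectors form a basis of $\cV_T$.

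\emph{Conclusion.} On $\mathcal U$, hence on $\mathcal P$, the coefficients of the $Y_i$ commute and $Y_i=m_i/\lda+O(\lda^{-2})$. The equation $Q_i'=Y_iQ_i$ then has a unique solution $Q_i=\lda^{m_i}(1+O(\lda^{-1}))$, whose coefficients are polynomials in those of $Y_i$. On $\mathcal U$, its eigenvalues in the Bethe basis are the polynomials $\prod_{\beta_j=\alpha_i}(\lda-w_j)$. So the coefficients of negative powers of $\lda$ vanish on $\mathcal U$, hence on $\mathcal P$. This proves \eqref{SQ}. Uniqueness follows from the linear independence of the $\alpha_i$.

On a Bethe vector, the left side of \eqref{miura} is a rational function of $\lda$. It has no double pole at $w_j$, because $(\beta_j,\beta_j)=2(\rho,\beta_j)$, and its residue there is $-\cB_j=0$. Its residue at $z_r$ is $\mathcal{E}_r$, which is the eigenvalue of $\mathsf{H}_r$. The double poles at the $z_r$ and the values at infinity of the two sides also agree. So \eqref{miura} holds on $\mathcal U$. After subtracting the same identity for $\beta=0$, it involves only the parameters \eqref{par}. It therefore holds on $\mathcal P$, and descends to $\cV$.
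\end{proof}

\begin{corollary}\label{cor:spec}
Under the assumptions of Theorem \ref{thm:baxter}, the Gaudin Hamiltonians belong to the commutative algebra generated by the coefficients of the $Q_i$. Every joint eigenvalue of $S(\lda)$ on $\cV$ has the form \eqref{eig} for some $w_1,\dots,w_m\in\CC$. The Bethe equation $\cB_j=0$ holds for each $w_j$ which differs from the other $w_l$ and from the $z_r$.
\end{corollary}

\begin{proof}
By \eqref{miura}, the series $\sum_r\mathsf{H}_r/(\lda-z_r)$ has coefficients in that algebra, and they determine the $\mathsf{H}_r$ linearly. Let the $w_j$ be the roots of the eigenvalues of the $Q_i$. The right side of \eqref{miura} has poles only at the $z_r$, so the residue $-\cB_j$ of the left side vanishes.
\end{proof}

\begin{remark}
A rational function of the form \eqref{eig} which satisfies the Bethe equations is the Cartan part of a Miura oper, in the sense of \cite{FF,LVY1}. Equation \eqref{miura} is the quadratic component of the Miura transformation. When some of the $w_j$ collide, it still makes sense, although the Bethe equations do not.
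\end{remark}

\section{Affine Gaudin model}\label{sec:affine}

\paragraph{Algebraic setup:} Let $\mathring\g$ be a finite-dimensional simple Lie algebra with Cartan subalgebra $\mathring\h$, and take
\[
\g=\mathring\g[x,x^{-1}]\oplus\CC\delta\oplus\CC d\,.
\]
Here $\delta$ is central, $d=x\partial_x$ and $(\delta,d)=1$. Since $(\alpha_i,\delta)=0$, the component of $S$ along $\delta$ is a scalar. It is the twist function
\[
\varphi(\lda)=S_\delta(\lda)=(\mu,\delta)+\sum_r\frac{(\Lambda_r,\delta)}{\lda-z_r}\,.
\]

\paragraph{Lax matrix and monodromy:} Let $\mu$ be generic, so that $(\mu,\delta)\neq0$. Modulo the centre, the classical Lax matrix is a connection $\varphi(\lda)\,x\partial_x+A(x,\lda)$ on a circle, and conjugation acts by gauge transformations. The series $\sigma$ of Theorem \ref{thm:formula} brings it to the form $\varphi\,x\partial_x+\mathring\sigma(\lda)$ with $\mathring\sigma$ in $\mathring\h$. So the monodromy matrix is conjugate to $\exp(-2\pi i\,\mathring\sigma/\varphi)$. Its traces are the non-local integrals of motion of the field theory.

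\paragraph{Quantum description:} For a finite-dimensional $\mathring\g$-module $U$, put
\[
\mathcal{T}_U(\lda)=\sum_{\varpi}\exp\Big(-\frac{2\pi i\,S_\varpi(\lda)}{\varphi(\lda)}\Big)\,,
\]
where $\varpi$ runs over the weights of $U$, with multiplicities. By Theorem \ref{thm:comm}, the coefficients of these series in $\lda^{-1}$ commute, for all $U$. By Theorem \ref{thm:formula}, they are well defined on every weight space, and their classical limits are the traces of the monodromy matrix. Their eigenvalues are given by Corollary \ref{cor:spec}. For $\nu\in\mathring\h$, the first Hamiltonian which is not linear in the currents is, by \eqref{low},
\[
S_{\nu,2}=\sum_rz_r\,\nu^{(r)}+\sum_{\alpha+n\delta>0}\frac{(\nu,\alpha)}{(\mu,\alpha)+n(\mu,\delta)}\,F_{\alpha+n\delta}\,E_{\alpha+n\delta}\,.
\]
The sum is over positive real roots, and the generators act diagonally. The denominator is responsible for the non-locality in $x$.

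\paragraph{Twists on a wall:} Let the $V_r$ be integrable and let $\gamma$ be dominant integral. For non-zero $\eta\in\Gamma$ we have $(\eta,\eta)\ge0$ and $(\gamma+\rho,\eta)>0$. So Theorems \ref{thm:comm} and \ref{thm:baxter} apply to every dominant $\mu$, with no further assumption. For $\mu=0$, we obtain Baxter operators for the affine Gaudin model with regular singularities. They act on the spaces of multiplicities in $V_1\otimes\dots\otimes V_N$, that is, on the graded components of coset modules. For $\mu=d$, we have $\mathfrak{l}=\mathring\g+\h$, and the twist function is of the kind considered in \cite{GLVW}.

\section{Conclusion}\label{sec:ccl}

We constructed commuting higher Hamiltonians for the Gaudin model of every symmetrisable Kac--Moody algebra, and showed that they are generated by polynomial Baxter operators whose eigenvalues are Miura opers. The only source of commutativity is the quantum closure relation for the quadratic Hamiltonians of the model with two additional orbits. In finite type, this gives higher Hamiltonians without any use of the critical level.

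Several questions are not settled here. The closed formula and the classical limit were established for generic twists only. Condition \eqref{A1} excludes non-zero twists with $(\mu,\delta)=0$ in affine type, and hence the shift of argument models of \cite{FF} related to the AKNS hierarchy. We showed that every eigenvalue is a Miura oper, but not which Miura opers occur in a given module. Finally, the eigenvalues predicted in \cite{LVY1} for the local Hamiltonians are expressed through the Miura oper, which is now available as an operator. It would be interesting to use this to prove that the corresponding operators are integrals of local densities.

\begin{thebibliography}{FMTV}

\bibitem[Bl]{Bl} C.~Bloch, \emph{Sur la th\'eorie des perturbations des \'etats li\'es}, Nucl. Phys. 6 (1958), 329--347.

\bibitem[CDS]{CDS} V.~Caudrelier, M.~Dell'Atti, A.~A.~Singh, \emph{Lagrangian multiforms on coadjoint orbits for finite-dimensional integrable systems}, Lett. Math. Phys. 114 (2024), 34.

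\bibitem[CT]{CT} A.~Chervov, D.~Talalaev, \emph{KZ equation, $G$-opers, quantum Drinfeld--Sokolov reduction and quantum Cayley--Hamilton identity}, arXiv:hep-th/0607250.

\bibitem[FF]{FF} B.~Feigin, E.~Frenkel, \emph{Quantization of soliton systems and Langlands duality}, Adv. Stud. Pure Math. 61 (2011), 185--274.

\bibitem[FFR]{FFR} B.~Feigin, E.~Frenkel, N.~Reshetikhin, \emph{Gaudin model, Bethe ansatz and critical level}, Comm. Math. Phys. 166 (1994), 27--62.

\bibitem[FFT]{FFTL} B.~Feigin, E.~Frenkel, V.~Toledano Laredo, \emph{Gaudin models with irregular singularities}, Adv. Math. 223 (2010), 873--948.

\bibitem[FJMM]{FJMM} B.~Feigin, M.~Jimbo, T.~Miwa, E.~Mukhin, \emph{Finite type modules and Bethe ansatz equations}, Ann. Henri Poincar\'e 18 (2017), 2543--2579.

\bibitem[FMTV]{FMTV} G.~Felder, Y.~Markov, V.~Tarasov, A.~Varchenko, \emph{Differential equations compatible with KZ equations}, Math. Phys. Anal. Geom. 3 (2000), 139--177.

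\bibitem[Fr]{Fr} T.~Franzini, \emph{Wakimoto construction for double loop algebras and $\zeta$-function regularisation}, arXiv:2406.17855.

\bibitem[FY]{FY} T.~Franzini, C.~Young, \emph{Quartic Hamiltonians, and higher Hamiltonians at next-to-leading order, for the affine $\mathfrak{sl}_2$ Gaudin model}, J. Phys. A 56 (2023).

\bibitem[FH]{FH} E.~Frenkel, D.~Hernandez, \emph{Baxter's relations and spectra of quantum integrable models}, Duke Math. J. 164 (2015), 2407--2460.

\bibitem[GLVW]{GLVW} D.~Gaiotto, J.~H.~Lee, B.~Vicedo, J.~Wu, \emph{Kondo line defects and affine Gaudin models}, JHEP 01 (2022), 175.

\bibitem[Ga]{Ga} M.~Gaudin, \emph{Diagonalisation d'une classe d'hamiltoniens de spin}, J. Physique 37 (1976), 1087--1098.

\bibitem[Ka]{Kac} V.~G.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[LVY1]{LVY1} S.~Lacroix, B.~Vicedo, C.~Young, \emph{Affine Gaudin models and hypergeometric functions on affine opers}, Adv. Math. 350 (2019), 486--546.

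\bibitem[LVY2]{LVY2} S.~Lacroix, B.~Vicedo, C.~Young, \emph{Cubic hypergeometric integrals of motion in affine Gaudin models}, Adv. Theor. Math. Phys. 24 (2020), 155--187.

\bibitem[LN]{LN} S.~Lobb, F.~Nijhoff, \emph{Lagrangian multiforms and multidimensional consistency}, J. Phys. A 42 (2009), 454013.

\bibitem[MO]{MO} D.~Maulik, A.~Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem[MTV]{MTV} E.~Mukhin, V.~Tarasov, A.~Varchenko, \emph{Schubert calculus and representations of the general linear group}, J. Amer. Math. Soc. 22 (2009), 909--940.

\bibitem[RV]{RV} N.~Reshetikhin, A.~Varchenko, \emph{Quasiclassical asymptotics of solutions to the KZ equations}, in: Geometry, Topology and Physics for Raoul Bott, International Press, 1995, 293--322.

\bibitem[Ry]{Ry} L.~Rybnikov, \emph{The argument shift method and the Gaudin model}, Funct. Anal. Appl. 40 (2006), 188--199.

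\bibitem[SV]{SV} V.~Schechtman, A.~Varchenko, \emph{Arrangements of hyperplanes and Lie algebra homology}, Invent. Math. 106 (1991), 139--194.

\bibitem[Va1]{Va1} A.~Varchenko, \emph{Critical points of the product of powers of linear functions and families of bases of singular vectors}, Compositio Math. 97 (1995), 385--401.

\bibitem[Va2]{Va2} A.~Varchenko, \emph{Quantum integrable model of an arrangement of hyperplanes}, SIGMA 7 (2011), 032.

\bibitem[Vi]{Vi} B.~Vicedo, \emph{On integrable field theories as dihedral affine Gaudin models}, Int. Math. Res. Not. (2020), 4513--4601.

\bibitem[Yo]{Yo} C.~Young, \emph{An analog of the Feigin--Frenkel homomorphism for double loop algebras}, J. Algebra 588 (2021).

\end{thebibliography}

\end{document}
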